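\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\def\bsigma{{\boldsymbol\sigma}}
\def\bm{{\boldsymbol m}}
\def\bu{{\boldsymbol u}}
\def\bzero{{\boldsymbol 0}}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\reals{{\mathbb R}}
\def\ALG{{\sf ALG}}
\def\SDP{{\sf SDP}}
\def\Par{{\sf P}}
\def\tr{{\rm tr}}
\def\diag{{\rm diag}}
\def\op{{\rm op}}
\def\de{{\rm d}}
\def\da{{\partial a}}
\def\<{\langle}
\def\>{\rangle}
\def\eps{\varepsilon}
\def\tpsi{\widetilde\psi}
\def\cG{{\mathcal G}}
\def\cS{{\mathcal S}}

\title{Optimization of smoothed cost functions\\ and the spin glass threshold}
\author{Claude}
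\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Gaussian mixed $p$-spin model with mixture $\xi$, message passing reaches an energy $\ALG(\xi)$ per spin, given by an extended Parisi formula, provided that this formula has an optimizer.

We show that the same formula gives an algorithmic guarantee far outside the mean field setting. Let $H$ be a sum of independent random terms of bounded arity on $\{+1,-1\}^N$. An adversary chooses the interaction hypergraph and the laws of the terms, including their means. We require that the randomness be bounded or Gaussian, that little of it be carried by any one pair of spins, and that the means not be exponentially large. Then a polynomial-time algorithm beats the average of $H$ by $\sum_i\ALG(\xi_i)-\eps N$, where $\xi_i$ records the variances of the couplings at spin $i$. No assumption is made on girth, regularity, or the existence of an optimizer. The algorithm is a Brownian motion in the cube whose covariance is repeatedly chosen by a semidefinite program.
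\end{abstract}

\section{Introduction: Optimization between worst case and mean field}

We study the problem
\begin{align*}
\mbox{maximize}&\;\;\;\; H(\bsigma)=\sum_a\psi_a(\bsigma_{\da})\,,\\
\mbox{subj. to}&\;\;\;\; \bsigma\in\{+1,-1\}^N\,.
\end{align*}
Each term involves a set $\da\subseteq[N]$ of spins, with $2\le|\da|\le k$, and the $\psi_a$ are independent random functions. An adversary chooses the sets $\da$ and the laws of the $\psi_a$. Deterministic terms are allowed, so $H$ may be a worst-case polynomial of degree $k$ plus noise. We ask how far above a random assignment a polynomial-time algorithm can get.

The reference case is the mixed $p$-spin model. There $H$ is a centered Gaussian process with covariance $N\xi(\<\bsigma,\bsigma'\>/N)$, for a \emph{mixture} $\xi(t)=\sum_{p=2}^kc_p^2t^p$. Given $\gamma:[0,1)\to\reals_{\ge0}$, let $\Phi_\gamma$ solve
\[
\partial_t\Phi_\gamma+\tfrac12\xi''(t)\big(\partial_x^2\Phi_\gamma+\gamma(t)(\partial_x\Phi_\gamma)^2\big)=0\,,\qquad \Phi_\gamma(1,x)=|x|\,,
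\]
and set
\begin{equation}\label{eq:ALG}
\Par(\gamma):=\Phi_\gamma(0,0)-\frac12\int_0^1t\,\xi''(t)\gamma(t)\,\de t\,,\qquad
\ALG(\xi):=\inf_{\gamma\in\mathscr L}\Par(\gamma)\,.
\end{equation}
Here $\mathscr L$ consists of those $\gamma\ge0$ for which $\xi''\gamma$ is integrable and has bounded variation on each $[0,t]$, $t<1$. Rescaling gives $\ALG(c\,\xi)=\sqrt c\,\ALG(\xi)$.

Montanari's report \cite{Mon24} culminates in two theorems about this quantity. (It minimizes $H$, so its signs are opposite to ours.) The first, from \cite{EMS21}, says that the energy $N\ALG(\xi)-o(N)$ can be reached efficiently if the infimum in \eqref{eq:ALG} is attained. The second, proved in \cite{HS21} for even $\xi$, says that Lipschitz algorithms do no better. The report ends by asking for results on richer distributions of cost functions. We extend the first theorem, for Ising spins, to the Hamiltonians above.

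\subsection{Two starting points: Spin glass algorithms and semi-random models}

Earlier work falls into two groups.
\begin{enumerate}
\item \emph{Sharp constants for structured randomness.} Subag \cite{Sub21} introduced Hessian ascent on the sphere. Incremental message passing for Ising spins was developed in \cite{Mon19,EMS21}. It was carried over to locally tree-like regular graphs in \cite{EMS23}, and to sparse random constraint satisfaction problems (CSPs) in \cite{CHM23}, again assuming attainment in \eqref{eq:ALG}. For the Sherrington--Kirkpatrick (SK) model, \cite{JSS24} gave a Hessian ascent on the cube, and \cite{HCKO26} obtained a running time polynomial in the accuracy. The algorithms of \cite{IS23} tolerate corruption of a small principal minor. That adversary sees the noise, while ours does not but acts on all couplings. Each of these analyses relies on a mean field or tree-like structure.

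\item \emph{Adversarial structure without sharp constants.} Barak et al.\ \cite{BMO15} beat a random assignment by a fraction of order $1/\sqrt\Delta$ on instances of degree $\Delta$, for XOR constraints of odd arity and for triangle-free CSPs. In Feige's smoothed model \cite{Fei07}, a worst-case instance has its signs randomly perturbed. This model has been studied mostly for refutation \cite{GKM21}.
\end{enumerate}
Our result has the constant of the first group in a model of the second kind. A non-algorithmic precursor is due to Bates and Sohn \cite{BS25}, who bound the free energy of balanced multi-species models from below by that of a single-species model.

\section{Reaching the threshold with independent terms}

We identify a function on the hypercube with its multilinear extension $g(\bm)=\sum_Sg_S\prod_{i\in S}m_i$. Thus $g(\bzero)$ is its average. We write $\|g\|_r=(\sum_{S\neq\emptyset}|g_S|^r)^{1/r}$, and use $a\ni i$ as shorthand for $i\in\da$.

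Let $\tpsi_a=\psi_a-\E\psi_a$ and $w_a=\E\|\tpsi_a\|_2^2$. We treat two cases. In the \emph{bounded} case, $\|\tpsi_a\|_2\le b_a$ almost surely for deterministic numbers $b_a$. In the \emph{Gaussian} case, every $\tpsi_a$ has jointly Gaussian coefficients and we put $b_a^2=w_a$. The assumptions involve two numbers $0<\delta\le\delta_0$:
\begin{itemize}
\item[(A1)] $\sum_{a\ni i}w_a\le1$ for every $i$.
\item[(A2)] $\sum_{a\ni i,j}b_a^2\le\delta$ for all $i\ne j$.
\item[(A3)] $\|\E H\|_1\le MN$, where $M:=e^{\delta_0/\delta}$.
\end{itemize}
The first fixes the scale. For unweighted instances, the second says that codegrees are small compared with the maximum degree. With $v_S:={\rm Var}(H_S)$, the \emph{local mixture} at $i$ is
\[
\xi_i(t):=\sum_{S\ni i,\ |S|\ge2}\frac{v_S}{|S|}\,t^{|S|}\,.
\]

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $\eps>0$ there are $\delta_0>0$ and a randomized algorithm with the following property. Assume {\rm (A1)--(A3)} for some $\delta\le\delta_0$. The algorithm receives the coefficients of $H$ and the mixtures $\xi_i$, and runs in time polynomial in $N$ and $\|H\|_1$. For all $H$ outside an event of probability $e^{-\delta_0N/\delta}$, it returns, with probability at least $1-e^{-N}$, a configuration $\bsigma\in\{+1,-1\}^N$ such that
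\begin{equation}\label{eq:main}
H(\bsigma)\ \ge\ H(\bzero)+\sum_{i=1}^N\ALG(\xi_i)-\eps N\,.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:main}
Some comments on this statement are in order.
\begin{enumerate}
\item The mixed $p$-spin model is a special case. Its multilinear coefficients are independent Gaussians. After rescaling, and conditioning on the coefficients of degree at most one, we have $\delta=O(1/N)$ and $\xi_i\to\xi$. The proof allows us to replace $\xi_i$ in \eqref{eq:main} by any sufficiently close mixture. So we recover the energy in the Ising case of Theorem 1 of \cite{Mon24}, without the attainment hypothesis. Moreover, the guarantee survives the addition of any deterministic polynomial of degree $k$ with coefficients of size at most $e^{cN}$. (The running time is polynomial in that size.)
\item By \cite{HS21}, Lipschitz algorithms cannot exceed the main term of \eqref{eq:main} on even mixed $p$-spin models. Improving the bound for those models would therefore cross that barrier.
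\item Some condition like (A2) is necessary. For $\pm1$ couplings on a perfect matching, $\xi_i(t)=t^2/2$, but $\max H=N/2$, which is smaller than $N\ALG(t^2/2)$.
\item As in \cite{EMS21}, real arithmetic and Gaussian sampling have unit cost. The algorithm contains a finite table that depends only on $k$ and $\eps$. If all the $\xi_i$ are multiples of one $t^p$, they need not be supplied.
\end{enumerate}
\end{remark}

\subsection{Two examples: Smoothed XOR and inhomogeneous max-cut}

\begin{corollary}\label{cor:xor}
Fix $k\ge2$ and $\eps>0$. There is $c>0$ such that the following holds. Take any Max-$k$-XOR instance with $n_{\rm cl}$ constraints and degrees $d_i\le\Delta$, $\Delta\ge2$, in which any two variables share at most $c\Delta/\log\Delta$ constraints. Flip each right-hand side independently with probability $\pi$. Then, with probability at least $1-2e^{-N}$, one can satisfy in polynomial time at least
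\[
\frac{n_{\rm cl}}2+\sqrt{\frac{\pi(1-\pi)}k}\;\ALG(t^k)\sum_i\sqrt{d_i}-\eps N\sqrt\Delta
\]
constraints of the perturbed instance.
\end{corollary}

\begin{proof}
Take $H=\Delta^{-1/2}\sum_aJ_a\prod_{i\in\da}\sigma_i$, where the $J_a$ are the perturbed signs. The number of satisfied constraints is $(n_{\rm cl}+\sqrt\Delta H)/2$. We have $w_a\le1/\Delta$, $b_a^2=4/\Delta$ and $\|\E H\|_1\le N\sqrt\Delta$. So (A1)--(A3) hold with $\delta=4c/\log\Delta$ when $c$ is small. Finally, $\xi_i=4\pi(1-\pi)d_it^k/(k\Delta)$.
\end{proof}

Theorem \ref{thm:main} applies in the same way to arbitrary predicates with randomly flipped literals, since the coefficients within one term may be dependent.

\begin{corollary}\label{cor:cut}
Fix $\eps>0$. There is $C$ such that the following holds. Let a graph on $[N]$ have independent edges with arbitrary probabilities $\pi_{ij}\in[0,1]$ and expected average degree $\bar d$. Put $D_i=\sum_j\pi_{ij}(1-\pi_{ij})$, and assume $D:=\max_iD_i\ge C\log(2+\bar d)$. Then, with probability at least $1-2e^{-N}$, one can find in polynomial time a cut of size at least
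\[
\frac{|E|}2+\frac{\ALG(t^2/2)}2\sum_i\sqrt{D_i}-\eps N\sqrt D\,.
\]
\end{corollary}

\begin{proof}
Take $H=-D^{-1/2}\sum_{(i,j)\in E}\sigma_i\sigma_j$, with one term for each pair of vertices, and $b_a^2=\delta=1/D$. Then $\|\E H\|_1\le N\bar d$ and $\xi_i=D_it^2/(2D)$. The cut size is $(|E|+\sqrt DH)/2$.
\end{proof}

The recent preprint \cite[Theorem 1.3]{Che26}, building on \cite{Lop26}, shows that the SK model has no overlap gap. With \cite{EMS21}, this identifies $\ALG(t^2/2)$ as the Parisi constant $\Par_*\approx0.763$. The constant in Corollary \ref{cor:cut} is then optimal even with unlimited computation, because it gives the true maximum cut of Erd\H os--R\'enyi graphs of large degree \cite{DMS17}. None of our proofs uses this identification.

\subsection{The algorithm}

Each spin follows a prescribed martingale in $[-1,1]$, driven by its own Brownian motion. The Hamiltonian enters only through the correlations between these Brownian motions. Walks steered by a semidefinite program are familiar from discrepancy theory \cite{Ban10} and from rounding \cite{ABG18,EN19}. The idea of prescribing a one-spin martingale comes from \cite{Mon19,EMS21}.

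Let $B$ be a standard Brownian motion and $\omega$ an independent standard Gaussian label. A \emph{control} is a real trigonometric polynomial
\[
\varphi=\varphi\big(\omega,\,B_{1/n},\,B_{2/n}-B_{1/n},\dots,B_1-B_{1-1/n}\big),\qquad|\varphi|\le1,\quad\E\varphi=0,
\]
for some $n$. It defines
\[
m(t):=\E[\varphi\,|\,\omega,(B_s)_{s\le t}]=m(0)+\int_0^tu(s)\,\de B_s\,,\qquad q(t):=\E\,m(t)^2\,.
\]
Note that $q'=\E u^2$ and $\int_0^1\E u^2\le1$. Gaussian averaging only rescales Fourier coefficients. Hence $m(t)$ and $u(t)$ are explicit bounded functions of $t$, $\omega$ and the increments seen so far. They are Lipschitz in all these arguments on each interval $[(j-1)/n,j/n)$.

For $L\ge2$ and a symmetric matrix $X$ with zero diagonal, define
\begin{equation}\label{eq:SDP}
\SDP(X):=\max\big\{\<X,R\>:\;R_{ii}=1\ \ \forall i,\;\;0\preceq R\preceq LI\big\}\,.
\end{equation}
We apply this to $X(\bm,\bu):=\diag(\bu)\nabla^2H(\bm)\diag(\bu)$, whose diagonal vanishes by multilinearity. Assign to each spin $i$ a control from a fixed finite set, with processes $m_i,u_i,q_i$. Choose a step $h$ whose grid refines the grids of these controls.
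\begin{enumerate}
\item Draw independent labels $\omega_i$ and set $B_i(0)=0$.
\item For $t=0,h,\dots,1-h$, compute $\bm(t)$ and $\bu(t)$. Find a feasible $R_t$ within $\eps$ of the optimum in $\SDP(X(\bm(t),\bu(t)))$. Add a ${\sf N}(0,hR_t)$ vector to $(B_i)_{i\le N}$.
\item Draw $\sigma_i\in\{+1,-1\}$ independently with means $m_i(1)$.
\end{enumerate}

\begin{theorem}\label{thm:control}
Fix $k$, $\eps$ and a finite set of controls. There are $L$ and $\delta_0$ such that the following holds under {\rm (A1)--(A3)}, for all $H$ outside an event of probability $e^{-\delta_0N/\delta}$. For every assignment of the controls to the spins, the algorithm with a suitable $1/h={\rm poly}(N,\|H\|_1)$ satisfies
\[
\E[H(\bsigma)\,|\,H]\ge H(\bzero)+\sum_i\int_0^1\E|u_i(t)|\,\sqrt{\tau_i(t)}\,\de t-\eps N\,,\qquad
\tau_i(t):=\frac{\de}{\de t}\sum_{S\ni i}v_S\prod_{l\in S\setminus i}q_l(t)\,.
\]
\end{theorem}

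If $q_l(t)=t$ for all $l$, then $\tau_i=\xi_i''$. This motivates calling a control \emph{$\eps$-regular} when $q(0)\le\eps$ and $\int_0^1|q'-1|\le\eps$. Write $V(\xi,\varphi):=\int_0^1\sqrt{\xi''(t)}\,\E|u(t)|\,\de t$.

\begin{proposition}\label{prop:dual}
For every mixture $\xi$ and every $\eps>0$, some $\eps$-regular control has $V(\xi,\varphi)\ge\ALG(\xi)-\eps$.
\end{proposition}

These two statements are proved in Sections \ref{sec:SDP} and \ref{sec:dual}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For every control and all nonnegative $\tau,\tilde\tau$, Cauchy--Schwarz gives
\begin{equation}\label{eq:cont}
\Big|\int_0^1\E|u|\,(\sqrt\tau-\sqrt{\tilde\tau})\,\de t\Big|\le\|\tau-\tilde\tau\|_{L^1}^{1/2}\,.
\end{equation}
Fix a small $\eps'$. Let $V^*(\xi)$ be the supremum of $V(\xi,\varphi)$ over $\eps'$-regular controls. By Proposition \ref{prop:dual}, $V^*\ge\ALG-\eps'$. By \eqref{eq:cont}, $V^*$ and the functions $V(\,\cdot\,,\varphi)$ are equicontinuous in $\xi$.

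By (A1), all the $\xi_i$ lie in the compact set of mixtures with $\xi'(1)\le1$. Take a fine finite net of this set. Attach to each net point an $\eps'$-regular control that is within $\eps'$ of $V^*$, and give spin $i$ the control $\varphi_i$ of the net point nearest to $\xi_i$. Then $V(\xi_i,\varphi_i)\ge V^*(\xi_i)-3\eps'\ge\ALG(\xi_i)-4\eps'$. The continuity of $V^*$ also justifies the replacement in Remark \ref{rem:main}(1).

Regularity gives $|q_l(t)-t|\le2\eps'$. Since $\sum_{S\ni i}v_S\le1$, it follows that $\|\tau_i-\xi_i''\|_{L^1}\le C(k)\eps'$. For small $\eps'$, Theorem \ref{thm:control} and \eqref{eq:cont} now give \eqref{eq:main} in expectation over the algorithm, with $\eps/2$ in place of $\eps$.

Finally, $|H(\bsigma)-H(\bzero)|\le\|H\|_1$. So a single run comes within $\eps/2$ of its expectation with probability at least $\eps/(4\|H\|_1+\eps)$. We repeat it polynomially many times and keep the best output.
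\end{proof}

\section{From semidefinite programs to energy gain}\label{sec:SDP}

The key fact is that $\SDP(X)$ is at least twice the sum of the row norms of the random part of $X$, up to a small error and whatever the mean of $X$. For a centered Wigner matrix this is the familiar value $2N$, cf.\ \cite{MS16}. The bound fails with such small probability that it holds at all points $(\bm,\bu)$ at once. We can then analyze the walk with $H$ frozen. The same separation of the two sources of randomness is used in \cite{Sub21,JSS24}.

We write $\|\cdot\|_\op$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $X_\pm$ for the positive and negative parts of $X$. For $i\ne j$ let $w_{ij}:=\sum_{a\ni i,j}w_a$. Assumptions (A1) and (A2) imply
\begin{equation}\label{eq:w}
w_a\le\delta\,,\qquad w_{ij}\le\delta\,,\qquad\sum_{j\ne i}w_{ij}\le k\,.
\end{equation}

\subsection{Step $\#1$: A trace inequality}

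Let $W=\sum_aW_a$. The $W_a$ are independent centered real symmetric matrices with zero diagonal, and $W_a$ is supported on $\da\times\da$. Assume that, for some $K\ge1$,
\begin{equation}\label{eq:moments}
\E\|W_a\|_F^2\le Kw_a\,,\qquad\E\|W_a\|_F^3\le K\sqrt\delta\,w_a\,.
\end{equation}
Put $s_{il}=\E W_{il}^2$ and $r_i^2=\sum_ls_{il}$, so that $s_{il}\le K\delta$ and $r_i^2\le K$. Define
\[
\Gamma[Z]:=\diag\Big(\sum_ls_{il}Z_{ll}\Big)_{i\le N}\,.
\]
This map has norm at most $K$ for both $\|\cdot\|_\op$ and $\|\cdot\|_F$. In this step, $C$ depends only on $k$ and $K$.

We begin with an approximate Dyson equation (see \cite{AEK19} for the general theory). We will not need its stability.

\begin{lemma}\label{lem:dyson}
Let $A$ be a deterministic symmetric matrix, $0<\eta\le1$ and $\delta\le1/(2K)$. Let $G=(A-W-{\rm i}\eta)^{-1}$ and $\bar G=\E G$. Then
\[
\big\|(A-{\rm i}\eta-\Gamma[\bar G])\bar G-I\big\|_F\le C\eta^{-4}\sqrt{\delta N}\,.
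\]
\end{lemma}

\begin{proof}
We have $(A-{\rm i}\eta)\bar G-I=\sum_a\E[W_aG]$. Let $G_a$ be the resolvent with $W_a$ deleted, and let $\cS_a[Z]=\E[W_aZW_a]$ for deterministic $Z$. Expand
\[
G=G_a+G_aW_aG_a+G_aW_aG_aW_aG\,.
\]
By independence and \eqref{eq:moments}, $\E[W_aG]$ equals $\E[\cS_a[G_a]G_a]$ up to an error of operator norm $C\eta^{-3}\sqrt\delta\,w_a$. Replacing $G_a$ by $G$ makes an error of the same size, because $\E\|G-G_a\|_\op\le\eta^{-2}\sqrt{K\delta}$. These errors have nonzero rows only in $\da$. By (A1), each row of their sum has length at most $C\eta^{-3}\sqrt\delta$. With $\cS=\sum_a\cS_a$, we obtain
\[
\big\|(A-{\rm i}\eta)\bar G-I-\E[\cS[G]G]\big\|_F\le C\eta^{-3}\sqrt{\delta N}\,.
\]

Next we replace $\cS$ by $\Gamma$. Let $\|Z\|_\op\le1$. For $i\ne j$ we have $|\cS[Z]_{ij}|\le Kw_{ij}$, and $\sum_{i\ne j}w_{ij}^2\le k\delta N$. On the diagonal,
\[
|\cS[Z]_{ii}-\Gamma[Z]_{ii}|\le K\sum_{a\ni i}w_a\Big(\sum_{l\ne l'\in\da}|Z_{ll'}|^2\Big)^{1/2}.
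\]
By Cauchy--Schwarz, the squares of these quantities sum to at most $C\sum_{l\ne l'}w_{ll'}|Z_{ll'}|^2\le C\delta N$. Hence $\|\cS[G]-\Gamma[G]\|_F\le C\eta^{-1}\sqrt{\delta N}$.

It remains to replace $\Gamma[G]$ by its mean. Fix $i$ and write $\Gamma[G]_{ii}=\tr(\Sigma G)$, where $\Sigma=\diag(s_{il})_{l\le N}$ and $\|\Sigma\|_F^2\le C\delta$. Let $P_a$ be the coordinate projection on $\da$. The Efron--Stein inequality gives
\[
{\rm Var}\,\tr(\Sigma G)\le\sum_a\E|\tr(\Sigma G_aW_aG)|^2\le K\eta^{-2}\sum_aw_a\,\E\|\Sigma G_aP_a\|_F^2\,.
\]
Now $G_aP_a=GP_a(I-W_aG_aP_a)$. The event $\|W_a\|_\op\le1$ is independent of $G_a$ and has probability at least $1/2$. Therefore $\E\|\Sigma G_aP_a\|_F^2\le8\eta^{-2}\E\|\Sigma GP_a\|_F^2$. By (A1), $\sum_aw_a\|\Sigma GP_a\|_F^2\le\|\Sigma G\|_F^2\le C\eta^{-2}\delta$. So the variance is at most $C\eta^{-6}\delta$, and
\[
\big\|\E[(\Gamma[G]-\Gamma[\bar G])G]\big\|_F\le C\eta^{-4}\sqrt{\delta N}\,.\qedhere
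\]
\end{proof}

\begin{lemma}\label{lem:trace}
For every $\eps>0$ there are $L\ge2$ and $\delta_1>0$, depending only on $\eps,k,K$, such that for $\delta\le\delta_1$ and \emph{every} deterministic symmetric matrix $A$,
\begin{equation}\label{eq:trace}
\tr A+L\,\E\,\tr(W-A)_+\ \ge\ 2\sum_ir_i-\eps N\,.
\end{equation}
\end{lemma}

The idea, close in spirit to Lehner's formula \cite{Leh99}, is as follows. If $A$ dominates $W$, the Dyson equation gives $A\approx Z^{-1}+\Gamma[Z]$ for some $Z\succ0$. The trace of the right side is at least $\sum_i(Z_{ii}^{-1}+r_i^2Z_{ii})\ge2\sum_ir_i$.

\begin{proof}
Testing against the projection on the negative eigenspace of $A$ gives $\E\,\tr(W-A)_+\ge\tr A_-$. Also $\tr(W-A)_+\ge\tr(W-A_+)_+$. So the left side of \eqref{eq:trace} is at least $\tr A_++(L-1)\E\,\tr(W-A_+)_+$. If this exceeds $2\sqrt KN$, we are done. It therefore suffices to prove $\tr A\ge2\sum_ir_i-\eps N$ under the conditions
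\[
A\succeq0\,,\qquad\tr A\le CN\,,\qquad\E\,\tr(W-A)_+\le CN/L\,.
\]

Fix $\kappa\in(0,1)$ and $\eta=\kappa^5$. Put $Y=A+2\kappa-W$, $G=(Y-{\rm i}\eta)^{-1}$ and $\bar G=\E G$. The expected number of eigenvalues of $Y$ below $\kappa$ is at most $CN/(\kappa L)$. Let $Z=\E[Y^{-1}\mathbf 1_{\{Y\ge\kappa\}}]$, so that $0\preceq Z\preceq I/\kappa$. Splitting the spectrum of $Y$ at $\kappa$ gives
\[
\bar G=Z+E_1+E_2\,,\qquad\|E_1\|_\op\le\eta\kappa^{-2}\,,\qquad\|E_2\|_F\le C\eta^{-1}\sqrt{N/(\kappa L)}\,.
\]

Let $\Pi$ be the spectral projection of $A$ on $[0,K/\kappa]$, and let $F=A+2\kappa-\Gamma[Z]$. Since $\|\Gamma[Z]\|_\op\le K/\kappa$,
\begin{equation}\label{eq:Pi}
{\rm rank}(I-\Pi)\le C\kappa N\,,\qquad\|\Pi F\|_\op\le C/\kappa\,,\qquad\tr(\Pi F)\le\tr F\,.
\end{equation}
We have the identity
\[
\Pi(A+2\kappa-{\rm i}\eta-\Gamma[\bar G])\bar G-\Pi FZ=\Pi F(E_1+E_2)-\Pi({\rm i}\eta+\Gamma[E_1])\bar G-\Pi\,\Gamma[E_2]\bar G\,.
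\]
Use $\|\bar G\|_F\le2\sqrt N/\kappa+\|E_2\|_F$ in the middle term and $\|\bar G\|_\op\le1/\eta$ in the last. Together with Lemma \ref{lem:dyson}, applied to $A+2\kappa$, this yields
\begin{equation}\label{eq:FZ}
\|\Pi FZ-\Pi\|_F\le C\sqrt N\big(\eta\kappa^{-3}+\eta^{-2}(\kappa L)^{-1/2}+\eta^{-4}\sqrt\delta\,\big)\le C\kappa^2\sqrt N\,.
\end{equation}
The last inequality holds once $L$ is large and $\delta$ is small in terms of $\kappa$.

Let $D=\diag(r_i)$. Since $Z\succeq0$, estimates \eqref{eq:Pi} and \eqref{eq:FZ} give
\begin{align*}
0\le\tr\big(\Pi(F-D)Z(F-D)\Pi\big)&\le\tr(\Pi F)-2\,\tr(\Pi D)+\tr(DZD)+C\kappa N\\
&\le\tr F-2\,\tr D+\tr(DZD)+C\kappa N\,.
\end{align*}
But $\tr\,\Gamma[Z]=\sum_lr_l^2Z_{ll}=\tr(DZD)$, so $\tr F+\tr(DZD)=\tr A+2\kappa N$. Taking $\kappa$ small completes the proof.
\end{proof}

\subsection{Step $\#2$: Uniformity over the cube}

Let $K_0\ge1$ bound $|u|$ for the controls in use, and let $\mathcal B=[-1,1]^N\times[-K_0,K_0]^N$. From now on, $C$ and $c$ depend only on $k$ and these controls. For $(\bm,\bu)\in\mathcal B$, the matrix $W=X(\bm,\bu)-\E X(\bm,\bu)$ is the sum of the blocks
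\[
W_a=\diag(\bu)\nabla^2\tpsi_a(\bm)\diag(\bu)\,,\qquad\|W_a\|_F\le C\|\tpsi_a\|_2\,.
\]
So \eqref{eq:moments} holds in both the bounded and the Gaussian case. The corresponding row norms $r_i(\bm,\bu)$ are deterministic functions. They are $C$-Lipschitz for the sup norm, by (A1) and the triangle inequality in $L^2$.

\begin{lemma}\label{lem:uniform}
For every $\eps\in(0,1)$ there are $L$ and $\delta_0$ such that, with probability at least $1-e^{-\delta_0N/\delta}$,
\[
\SDP(X(\bm,\bu))\ge2\sum_ir_i(\bm,\bu)-5\eps N\qquad\text{for all }(\bm,\bu)\in\mathcal B\,.
\]
\end{lemma}

\begin{proof}
Take $L$ from Lemma \ref{lem:trace}. Dualizing the diagonal constraints in \eqref{eq:SDP} gives
\begin{equation}\label{eq:dualSDP}
\SDP(X)=\min_{\lambda\in\reals^N}\big\{\tr\Lambda+L\,\tr(X-\Lambda)_+\big\}\,,\qquad\Lambda=\diag(\lambda)\,.
\end{equation}
Since $X$ has zero diagonal, $\tr(X-\Lambda)_+\ge\sum_i(\lambda_i)_-$. The objective is therefore at least $\|\lambda\|_1$, and a minimizer satisfies $\|\lambda\|_1\le L\|X\|_*$. For fixed $(\bm,\bu,\lambda)$, Lemma \ref{lem:trace} with $A=\Lambda-\E X$ shows that the objective has mean at least $2\sum_ir_i-\eps N$. This is the point at which an arbitrary mean is absorbed.

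\emph{Concentration.} The quantity $\tr(X-\Lambda)_+=\max_{0\preceq Q\preceq I}\<X-\Lambda,Q\>$ is a convex function of the coefficient vectors $y_a=\tpsi_a/b_a$. (Terms with $b_a=0$ are deterministic.) By (A2), its Euclidean Lipschitz constant is at most
\[
C\max_Q\Big(\sum_ab_a^2\sum_{l\ne l'\in\da}Q_{ll'}^2\Big)^{1/2}\le C\sqrt{\delta N}\,.
\]
A convex $1$-Lipschitz function of independent vectors in Euclidean unit balls deviates from its mean by $s$ with probability at most $Ce^{-cs^2}$ \cite{Mau91,Tal95}. The same holds for Gaussian vectors with covariance at most $I$. Hence
\begin{equation}\label{eq:conc}
\prob\big\{|\tr(X-\Lambda)_+-\E\,\tr(X-\Lambda)_+|\ge sN\big\}\le Ce^{-cs^2N/\delta}\,.
\end{equation}

\emph{Size and regularity of $X$.} We have $\|W\|_*=2\,\tr W_+$ and $\E\|W\|_*\le(N\E\|W\|_F^2)^{1/2}\le CN$. Apply the same concentration bound to $\tr W_+$, with $\bu=(1,\dots,1)$, at each vertex $\bm$ of the cube. By multilinearity, the Hessian at any other point is a convex combination of the Hessians at the vertices. Also $\|\E X\|_*\le C\|\E H\|_1$. So, outside an event of probability $C2^Ne^{-cN/\delta}$,
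\[
\sup_{\mathcal B}\|X(\bm,\bu)\|_*\le CMN\,.
\]
The map $X$ is a polynomial of degree at most $k$. Interpolation along rays through the origin extends this bound, with a larger $C$, to $2\mathcal B$. Markov's inequality for polynomials, applied along lines, then shows that $X$ is $CMN$-Lipschitz on $\mathcal B$ from the sup norm to the nuclear norm.

\emph{Union bound.} The objective in \eqref{eq:dualSDP} is $2L$-Lipschitz in $\|X\|_*$ and in $\|\lambda\|_1$. Take a sup-norm net of $\mathcal B$ with mesh $\eps/(CLM)$. Take an $\ell_1$ net of $\{\|\lambda\|_1\le CLMN\}$ with mesh $\eps N/(2L)$. Their product has at most $(CL^2M/\eps)^{3N}$ points.

Apply \eqref{eq:conc} with $s=\eps/L$ at all these points. Passing from an arbitrary $(\bm,\bu)$ and its dual minimizer to the net changes the objective by at most $2\eps N$, and changes $2\sum_ir_i$ by at most $\eps N$. This gives the claimed inequality. The total failure probability is at most
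\[
C(CL^2/\eps)^{3N}\exp\big\{(3\delta_0-c\eps^2/L^2)N/\delta\big\}+C2^Ne^{-cN/\delta}\,.
\]
Since $\delta\le\delta_0$, this is at most $e^{-\delta_0N/\delta}$ when $\delta_0$ is small enough.
\end{proof}

\subsection{Step $\#3$: The spins decouple}

Fix $H$. In the rest of this section, $\E$ refers to the randomness of the algorithm. Interpolate the walk in continuous time by
\[
\de(B_i)_{i\le N}=R_t^{1/2}\de\beta_t\,,
\]
where $R_t$ is constant on each step and $\beta$ is an $N$-dimensional Brownian motion independent of the labels. Since $(R_t)_{ii}=1$, each $B_i$ is a standard Brownian motion in the joint filtration. Thus each pair $(m_i,u_i)$ has exactly the law prescribed by its control. The constraint $R_t\preceq LI$ gives $\|R_t\|_F^2\le LN$, and this forces the spins to be nearly independent.

\begin{lemma}\label{lem:decouple}
If $L\delta\le1$, then for every $t\in[0,1)$,
\[
\sum_i\E\,r_i(\bm(t),\bu(t))\ge\sum_i\E|u_i(t)|\sqrt{\tau_i(t)}-C(L\delta)^{1/8}N\,.
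\]
\end{lemma}

\begin{proof}
Independence of the terms gives $r_i^2=u_i^2T_i$, where
\[
T_i=\sum_{a\ni i}T_{i,a}\,,\qquad T_{i,a}=\sum_{j\in\da\setminus i}u_j^2\;\E_\psi\big(\partial_i\partial_j\tpsi_a(\bm)\big)^2.
\]
Here $\E_\psi$ averages over the law of $\tpsi_a$ with $\bm$ held fixed. So $T_{i,a}$ depends only on the labels and paths of the spins in $\da\setminus i$. It is bounded by $Cw_a$, and it is $Cw_a$-Lipschitz in these paths for the sup norm.

Let $\tau_{i,a}$ be the mean that $T_{i,a}$ would have if the paths were independent. The derivative $\partial_i\partial_j\tpsi_a$ does not involve $m_j$. Distinct monomials in independent centered variables are orthogonal. Hence
\[
\sum_{a\ni i}\tau_{i,a}=\sum_{S\ni i}v_S\sum_{j\in S\setminus i}q_j'\prod_{l\in S\setminus\{i,j\}}q_l=\tau_i\,.
\]

For $J\subseteq[N]$, let $R^J_s$ be the corresponding principal submatrix of $R_s$. On an enlarged space, $(B_l)_{l\in J}=\int(R^J_s)^{1/2}\de B'_s$ for a standard $|J|$-dimensional Brownian motion $B'$ that is independent of the labels. Doob's inequality and $|\sqrt x-1|\le|x-1|$ give
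\[
\E\sup_{s\le1}\sum_{l\in J}|B_l(s)-B'_l(s)|^2\le4\rho_J^2\,,\qquad\rho_J^2:=\E\int_0^1\sum_{l\ne l'\in J}(R_s)_{ll'}^2\,\de s\,.
\]
Suppose $\da\cap\partial a'=\{i\}$, and let $J=(\da\cup\partial a')\setminus i$. Under independent paths, $T_{i,a}$ and $T_{i,a'}$ are independent. The coupling therefore gives
\[
\big|\E(T_{i,a}-\tau_{i,a})(T_{i,a'}-\tau_{i,a'})\big|\le Cw_aw_{a'}\rho_J\,.
\]
For a given $i$, the other pairs $a,a'\ni i$ have total weight $\sum w_aw_{a'}\le k\delta$, by \eqref{eq:w}.

We now sum $w_aw_{a'}\rho_J^2$ over $i,a,a'$. Pairs $l\neq l'$ that lie within $\da$, or within $\partial a'$, contribute at each time at most
\[
2k\sum_{l\ne l'}w_{ll'}R_{ll'}^2\le2k\delta LN\,.
\]
Pairs with one index in each set contribute at most
\[
2\sum_{l\ne l'}R_{ll'}^2\sum_{i\ne l,l'}w_{il}w_{il'}\le2k\delta LN\,.
\]
Since $\sum_i\sum_{a,a'\ni i}w_aw_{a'}\le N$, Cauchy--Schwarz yields $\sum_i\E(T_i-\tau_i)^2\le CN\sqrt{L\delta}$. The lemma follows from $\big|r_i-|u_i|\sqrt{\tau_i}\big|\le K_0|T_i-\tau_i|^{1/2}$ and Jensen's inequality.
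\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:control}]
The $m_i(0)$ are independent and centered, and the final rounding is independent and unbiased. By multilinearity, $\E H(\bm(0))=H(\bzero)$ and $\E H(\bsigma)=\E H(\bm(1))$. It\^o's formula gives
\[
\E H(\bsigma)-H(\bzero)=\frac12\int_0^1\E\<X(\bm(t),\bu(t)),R_t\>\,\de t\,.
\]
For every correlation matrix $R$, the function $\<X(\bm,\bu),R\>$ is $C\|H\|_1$-Lipschitz on $\mathcal B$ in the sup norm. Hence so is $\SDP(X(\bm,\bu))$. Within one step, $(\bm,\bu)$ moves by at most $C\sqrt{Nh}$ in expected sup norm. For a suitable inverse polynomial $h$, the integrand is therefore at least $\E\,\SDP(X(\bm(t),\bu(t)))-2\eps$.

Now apply Lemmas \ref{lem:uniform} and \ref{lem:decouple}. Decrease $\delta_0$ so that $C(L\delta_0)^{1/8}\le\eps$, and rename $\eps$.
\end{proof}

\section{From the Parisi functional to controls}\label{sec:dual}

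We now prove Proposition \ref{prop:dual}. When the infimum in \eqref{eq:ALG} is attained, \cite{EMS21} obtain a martingale with $q(t)=t$ from the optimality conditions. We use the minimax theorem instead, in the spirit of \cite{Mou23}. Because $\gamma\ge0$, minimax only yields $q(t)\ge t$. The main task is to remove the slack.

We may assume $\xi\ne0$, since $\ALG(0)=0$ and regularity does not depend on $\xi$. Let $z_t=\int_0^t\sqrt{\xi''}\,\de B$. Fix $n\ge2$, and put $t_j=j/n$ and $\nu_j=\xi'(t_j)-\xi'(t_{j-1})$. The $\nu_j$ are positive and non-decreasing.

A \emph{scheme} consists of a filtration $(\cG_j)_{j=0}^n$, a martingale $(\alpha_j)$ in $[-1,1]$ with $\alpha_0=0$, and adapted variables $Z_j\sim{\sf N}(0,\nu_j)$ with $Z_j$ independent of $\cG_{j-1}$. Set
\[
\mathcal V=\E\Big[\alpha_n\sum_jZ_j\Big]=\sum_j\E[\alpha_jZ_j]\,,\qquad q_j=\E\alpha_j^2\,.
\]
Let $\mathcal C$ be the closure of the set of vectors $(\mathcal V,q_1,\dots,q_n)$ that arise from schemes. It is compact. It is also convex, because two schemes can be mixed by a coin in $\cG_0$.

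\subsection{Step $\#1$: Minimax}

Let $\gamma\ge0$ be a step function that vanishes near $1$. The Cole--Hopf formula shows that $\Phi_\gamma$ is smooth in $x$ for $t<1$, is even, and satisfies $|\partial_x\Phi_\gamma|\le1$. As in \cite{AC15}, let
\[
\de x_t=\xi''(t)\gamma(t)\alpha(t)\,\de t+\de z_t\,,\qquad x_0=0\,,\qquad\alpha(t)=\partial_x\Phi_\gamma(t,x_t)\,.
\]
By It\^o's formula, $\alpha$ is a martingale from $0$ to ${\rm sign}(x_1)$, and $\E|x_1|=\Phi_\gamma(0,0)+\frac12\int\xi''\gamma\,\E\alpha^2$. On the other hand, $\E|x_1|=\E[\alpha(1)x_1]=\E[\alpha(1)z_1]+\int\xi''\gamma\,\E\alpha^2$. Hence
\begin{equation}\label{eq:AC}
\Par(\gamma)=\E[\alpha(1)z_1]+\frac12\int_0^1\xi''(t)\gamma(t)\big(\E\alpha(t)^2-t\big)\,\de t\,.
\end{equation}

Fix $y_1,\dots,y_{n-1}\ge0$ and $0<s<1/n$. Let $\gamma$ be constant on each $[t_j-s,t_j)$, with $\frac12\int\xi''\gamma=y_j$ there, and zero elsewhere. Then $\gamma\in\mathscr L$. Sampling $\alpha$ and $z$ at the times $t_j$ gives a scheme. Since $\E\alpha(t)^2$ is non-decreasing, \eqref{eq:AC} gives $\Par(\gamma)\le\mathcal V+\sum_jy_j(q_j-t_j+s)$. Letting $s\to0$,
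\[
\ALG(\xi)\le\max_{\mathcal C}\Big\{\mathcal V+\sum_{j<n}y_j(q_j-t_j)\Big\}\qquad\text{for all }y\ge0\,.
\]
The maximum is also nonnegative, as $\alpha_j={\rm sign}(Z_1)$ shows. By the minimax theorem, some point of $\mathcal C$ satisfies
\begin{equation}\label{eq:feasible}
\mathcal V\ge\ALG(\xi)\,,\qquad q_j\ge t_j\quad\text{for }1\le j<n\,.
\end{equation}

\subsection{Step $\#2$: Delaying information}

\begin{lemma}\label{lem:delay}
Given a scheme and $1\le j<n$, there is a scheme with the same $\mathcal V$ and the same $q_l$ for $l\ne j$, whose $j$-th second moment is at most $(q_{j-1}+q_{j+1})/2$.
\end{lemma}

\begin{proof}
Let $Y=Z_j+Z_{j+1}$, $\nu=\nu_j+\nu_{j+1}$ and $\theta=\nu_j/\nu\le1/2$. With a new independent standard Gaussian $\zeta$, define
\[
Z_j'=\theta Y+\sqrt{\theta(1-\theta)\nu}\;\zeta\,,\qquad Z'_{j+1}=Y-Z_j'\,.
\]
This pair has the same law as $(Z_j,Z_{j+1})$ and is independent of $\cG_{j-1}$. Replace $\cG_j$ by $\cG_{j-1}\vee\sigma(Z'_j)$, and add $\zeta$ to the later $\sigma$-fields. Keep $\alpha_n$, and let $\alpha'_l$ be its conditional expectations in the new filtration. Then $\mathcal V$ is unchanged, and $\alpha'_l=\alpha_l$ for $l\ne j$.

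Put $g=\E[\alpha_{j+1}-\alpha_{j-1}|\cG_{j-1},Y]$. We have $\alpha'_j-\alpha_{j-1}=\E[g|\cG_{j-1},Z'_j]$. Given $\cG_{j-1}$, the variable $g$ is a centered function of the Gaussian $Y$, whose correlation with $Z'_j$ is $\sqrt\theta$. Expanding in Hermite polynomials,
\[
\E(\alpha'_j-\alpha_{j-1})^2\le\theta\,\E g^2\le\tfrac12(q_{j+1}-q_{j-1})\,.\qedhere
\]
\end{proof}

By compactness, the lemma also holds for points of $\mathcal C$. Among the points that satisfy \eqref{eq:feasible}, choose one that minimizes $\sum_{j<n}q_j$. Put $e_j=q_j-t_j$, so that $e_0=0$ and $e_n\le0$.

If $e_j>0$, then $e_j\le(e_{j-1}+e_{j+1})/2$. Otherwise we could mix in a small amount of the delayed point, which would lower $q_j$ and preserve \eqref{eq:feasible}. This inequality fails at the first index where $e$ attains a positive maximum. Hence $q_j=t_j$ for all $j<n$, and $t_{n-1}\le q_n\le1$. In particular, there is an actual scheme with
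\begin{equation}\label{eq:scheme}
\mathcal V\ge\ALG(\xi)-1/n\,,\qquad|q_j-t_j|\le2/n\quad\text{for all }j\le n\,.
\end{equation}

\subsection{Step $\#3$: Back to continuous time}

We first realize this scheme on Brownian motion. Define $\tilde\alpha_j$ recursively as the non-decreasing function of $z_{t_j}-z_{t_{j-1}}$ whose law is the conditional law of $\alpha_j$ given $(\alpha_1,\dots,\alpha_{j-1})=(\tilde\alpha_1,\dots,\tilde\alpha_{j-1})$. Then $(\tilde\alpha_j)$ is a martingale in the Brownian filtration, with the same law as $(\alpha_j)$.

The monotone coupling maximizes the covariance between two given marginals. Applying this conditionally at each step gives $\E[\tilde\alpha_nz_1]\ge\mathcal V$. Write $m(t)=\E[\tilde\alpha_n|(B_s)_{s\le t}]=\int_0^tu\,\de B$ and $q(t)=\E m(t)^2$. By \eqref{eq:scheme} and the monotonicity of $q$,
\[
\int_0^1\sqrt{\xi''}\,\E|u|\,\de t\ge\ALG(\xi)-1/n\,,\qquad\sup_t|q(t)-t|\le3/n\,.
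\]

We need $q'$, and not only $q$, to be close to its target. This is achieved by a random delay. Let $s=n^{-1/2}$, and let $U$ be a function of the label $\omega$ that is uniform on $[0,s]$. Start the martingale at time $U$, drive it by $B_{U+\,\cdot}-B_U$, and stop it at time $1$. Call the result $\hat m$, with integrand $\hat u$. With $q=0$ at negative times,
\[
\E\hat u(t)^2=\frac{q(t)-q(t-s)}s\,,\qquad\text{so that}\qquad\int_0^1|\E\hat u^2-1|\,\de t\le9s\,.
\]
Because $\xi''$ is non-decreasing, the delay loses only the final interval:
\[
\int_0^1\sqrt{\xi''}\,\E|\hat u|\,\de t\ge\int_0^{1-s}\sqrt{\xi''}\,\E|u|\,\de t\ge\ALG(\xi)-\frac1n-\sqrt{s\,\xi''(1)}\,.
\]

Finally, $\hat m(1)$ is centered and bounded by one, so it is an $L^2$ limit of controls. To see this, condition on $\omega$ and on the increments over a fine grid. Approximate the result by a continuous compactly supported function bounded by one, extend it periodically, and take Fej\'er means. Then subtract the mean $\mu$ and divide by $1+|\mu|$.

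By the It\^o isometry, the initial values of these controls tend to $0$ in $L^2$, and their integrands tend to $\hat u$ in $L^2(\de t\otimes\de\prob)$. Hence $q(0)$, $\int|q'-1|$ and $V(\xi,\varphi)$ converge to the corresponding quantities for $\hat m$. Taking $n$ large proves Proposition \ref{prop:dual}. \qed

\section{Conclusions}

The extended Parisi formula was derived for a Gaussian model with complete symmetry among the spins. Theorem \ref{thm:main} shows that, as an algorithmic guarantee, it needs only independent noise that is spread over many pairs. Several questions remain.

\paragraph{Running time.} Our algorithm solves polynomially many semidefinite programs, so it is much slower than message passing. The proof also gives no explicit dependence of $\delta_0$ on $\eps$. Bounds like those of \cite{HCKO26} would require controls of explicit complexity.

\paragraph{Optimality for a given model.} We do not claim that \eqref{eq:main} is optimal for every law of $H$. It gives no credit for linear terms or for the mean $\E H$, and it uses the same clock $q_i(t)=t$ at all spins. Theorem \ref{thm:control} allows different clocks. It would be interesting to know when optimizing over them gives the exact threshold for Lipschitz algorithms.

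\paragraph{Very large means and very uneven degrees.} Assumption (A3) is used only to bound the size of a net, and may be unnecessary. The error $\eps N$ is measured on the scale of the largest degree. A multiplicative guarantee for degrees that span many scales is open.

\end{document}
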